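\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\affg}{\widehat{\mathfrak g}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\W}{\mathcal W}
\newcommand{\RR}{\mathfrak R}
\newcommand{\bL}{\overline L}
\newcommand{\bF}{\overline F}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\vac}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\le}{\leqslant}
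\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ch}{ch}

\title[Graded unitarity of $\W$-algebras of type $A$]
{On the graded unitarity of the $\W$-algebras arising from Argyres--Douglas theories of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the simple principal $\W$-algebra of $\sll_N$ at level $-N+N/(N+u)$ is graded unitary for all coprime $N$ and $u$. These are the vertex algebras attached to the Argyres--Douglas theories $(A_{N-1},A_{u-1})$. The filtration is the one predicted by physics, in which the generator of conformal weight $d$ has degree $d-1$. The invariant Hermitian form is nondegenerate on each of its steps, and definite with alternating signs on the successive orthogonal complements. The proof uses the coset construction and a deformation to the critical level.
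\end{abstract}

\maketitle

\section{Introduction}

This article is about a positivity property of the boundary minimal models of the principal $\W$-algebras of type $A$. Let $N\ge2$ and $u\ge1$ be coprime integers, and set
\[
\ell=-N+\frac{N}{N+u}.
\]
The universal principal $\W$-algebra $\W^\ell(\sll_N)$ is freely generated by fields $W_2,\dots,W_N$ of conformal weights $2,\dots,N$. Its simple quotient $\W_\ell(\sll_N)$ has central charge
\[
-\frac{(N-1)(u-1)(Nu+N+u)}{N+u},
\]
so it is not unitary for $u>1$. It is nevertheless expected to come from a unitary field theory in four dimensions, and this predicts the signs of its invariant form. We prove that prediction.

\subsection{Main results}
Let $V$ be a graded vector space with finite-dimensional components, equipped with a Hermitian form $\la-,-\ra$ for which the components are orthogonal. Let $F$ be an exhaustive increasing filtration by graded subspaces, with $F_{-1}=0$. We say that $F$ \emph{polarizes} the form if, for all $p$, the form is nondegenerate on $F_p$ and $(-1)^p\la-,-\ra$ is positive definite on $F_p\cap F_{p-1}^\perp$.

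A filtration of a vertex algebra is \emph{good} \cite{Li} if $\vac\in F_0$ and, for $a\in F_p$ and $b\in F_q$,
\[
a_{(n)}b\in F_{p+q}\quad(n\in\mathbb Z),\qquad a_{(n)}b\in F_{p+q-1}\quad(n\ge0).
\]
Let $V=\bigoplus_{h\in\mathbb Z_{\ge0}}V_h$ be a conformal vertex algebra with $V_0=\C\vac$ and an invariant bilinear form such that $(\vac,\vac)=1$. It is \emph{graded unitary} if it has an antilinear involutive automorphism $\sigma$ and a $\sigma$-stable good filtration, with $F_0=\C\vac$, that polarizes $\la a,b\ra=(\sigma a,b)$. This is the definition of Ardehali, Beem, Lemos and Rastelli \cite{ABLR}, see also \cite{BG}, for a purely even algebra concentrated in cohomological degree zero.

For $\W^\ell(\sll_N)$ and its quotients, put
\[
\RR_p=\operatorname{span}\Big\{(W_{d_1})_{(-n_1)}\cdots(W_{d_r})_{(-n_r)}\vac\ \colon\ n_i\ge1,\ \sum_i(d_i-1)\le p\Big\}.
\]

\begin{mainthm}\label{Th:A}
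For all coprime $N\ge2$ and $u\ge1$, the vertex algebra $\W_\ell(\sll_N)$ is graded unitary with respect to the filtration $\RR$.
\end{mainthm}

In particular, the signature of the form in conformal weight $h$ is $\sum_p(-1)^p\dim\gr^\RR_p\W_\ell(\sll_N)_h$.

To explain where the positivity comes from, set $\g=\sll_N$ and $k=-N+N/u$. By a theorem of Arakawa, Creutzig and Linshaw \cite{ACL},
\[
\W_\ell(\g)\cong\big(L_k(\g)\otimes L_1(\g)\big)^{\g[t]}.
\]
In Section \ref{Sec:Pol} we construct a filtration $F$ of $L_k(\g)$ by a recursion on the conformal weight. We show there that the filtration it induces on the commutant polarizes the form. That construction does not tell us how the induced filtration interacts with the generators $W_d$, or whether it is good. The larger part of the article is devoted to identifying it.

\begin{mainthm}\label{Th:B}
For every $p$, we have $\RR_p\W_\ell(\g)=\big(F_pL_k(\g)\otimes L_1(\g)\big)^{\g[t]}$.
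\end{mainthm}

\subsection{Motivations from physics}
The 4D/2D correspondence \cite{BLL} attaches a vertex algebra to each four-dimensional $\mathcal N=2$ superconformal field theory. Which vertex algebras arise in this way is a basic open question. Arakawa, Dai, Fasquel, Li and Moreau \cite{ADFLM} meet it in their study of rank one theories, where they point out several quasi-lisse vertex algebras with no known four-dimensional origin. Graded unitarity was introduced in \cite{ABLR} as an intrinsic necessary condition. It expresses reflection positivity of the parent theory, and the filtration records the $SU(2)_R$ charge.

The algebra $\W_\ell(\sll_N)$ is attached to the Argyres--Douglas theory $(A_{N-1},A_{u-1})$ \cite{CS,SXY}. The case $(N,u)=(2,3)$ is the original rank one theory of Argyres and Douglas. The filtration $\RR$ was proposed on the basis of computations of the Macdonald index \cite{Son,SXY}, see also \cite{FZ}. The use of signatures to recover a limit of this index is proposed in \cite{Jia}. These theories have no $\mathcal N=2$ Lagrangian and their Higgs branch is a point, so neither gauge theory nor the geometry of the associated variety explains the signs.

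\subsection{Connections with mathematical conjectures}
Most known results on graded unitarity are necessary conditions. Assuming the expected filtration, signs of Kac determinants restrict the central charge or the level. This is done in \cite{ABLR} for the Virasoro algebra and affine algebras of small rank, in \cite{BK} for $\W_3$, and in \cite{Kul} for simply-laced affine algebras. Positivity of the whole form, for the algebras known to come from four dimensions, is conjectured in \cite[Section 1]{ABLR}. Theorem \ref{Th:A} establishes it for the theories $(A_{N-1},A_{u-1})$ with $N$ and $u$ coprime. For $N=2$ the problem had been reduced to its analogue for affine $\sll_2$, as reported in \cite{Kul}.

In the other direction, Beem and Garner \cite{BG} proved that relative semi-infinite cohomology preserves graded unitarity, which settles the case of Lagrangian theories. Proposition \ref{Pro:coset} below adapts their K\"ahler identities, which go back to \cite{FGZ}.

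The alternation of signs is that of the Schmid--Vilonen conjecture on Hodge filtrations \cite{SV}. Following a filtration across reducibility points is also the method of Davis and Vilonen \cite{DV}, although we use no Hodge modules. The inequalities defining admissible modules in Section \ref{Sec:Contr} resemble the degree bounds for stable bases \cite{GN}. Our neutral modules are suggested by the spectral characters of Chari and Moura \cite{CM}.

We use type $A$ in an essential way, through the fact that no fundamental weight lies in the root lattice. Other types and non-principal nilpotent elements are not treated here.

\subsection{Organization of the paper}
Section \ref{Sec:Pre} fixes notation and states the results we quote. Section \ref{Sec:Pol} contains the positivity arguments. Section \ref{Sec:Contr} studies modules over a contraction of the affine algebra, which allow us to compare different levels. Section \ref{Sec:Neutral} compares the level $-N+N/u$ with the critical level. Theorems \ref{Th:A} and \ref{Th:B} are proved in Section \ref{Sec:W}.

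\section{Preliminaries}\label{Sec:Pre}

Let $\g$ be a complex simple Lie algebra, with Cartan subalgebra $\mathfrak h$ and invariant form normalized by $(\theta|\theta)=2$. Let $\affg$ be its affinization and $x(m)=x\otimes t^m$. Set
\[
\fu_\pm=t^{\pm1}\g[t^{\pm1}],\qquad\kappa=k+h^\vee,\qquad\gamma(\nu)=\tfrac12(\nu|\nu+2\rho).
\]
Let $\dagger$ be the antilinear anti-involution of $\g$ equal to $-1$ on a compact real form, and extend it by $x(m)^\dagger=x^\dagger(-m)$.

For $\nu$ dominant integral, $L_\g(\nu)$ is the simple $\g$-module of highest weight $\nu$. Its isotypic component in a $\g$-module is the component of \emph{type} $\nu$. Recall that
\begin{equation}\label{eq:gamma}
\gamma(\lambda)\le\gamma(\nu)\quad\text{for every weight $\lambda$ of $L_\g(\nu)$.}
\end{equation}
Our $\affg$-modules are graded by finite-dimensional $\g$-modules, $M=\bigoplus_{h\ge0}M_h$, with $x(m)M_h\subset M_{h-m}$. We call $h$ the \emph{depth}.

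\subsection{Highest-weight modules and the Laplacian}
Let $V_\g(k,\mu)$ be the Weyl module of level $k$ with $L_\g(\mu)$ in depth zero, and let $L_\g(k,\mu)$ be its simple graded quotient. For $\mu=0$ these are $V^k(\g)$ and $L_k(\g)$. For real $k$, the module $L_\g(k,\mu)$ has a nondegenerate $\dagger$-contravariant Hermitian form that is positive in depth zero.

Let $C_i(M)=\bigwedge^i\fu_-\otimes M$, with Chevalley--Eilenberg boundary $\partial$. The positive form $\la x(-m),y(-n)\ra=\delta_{m,n}(x^\dagger|y)$ identifies $C_i(M)$ with the graded cochains of $\fu_+$. The coboundary $\partial^\dagger$ is adjoint to $\partial$ for any contravariant form on $M$. If $M$ is a quotient of $V_\g(k,\mu)$, then on the component of $C_\bullet(M)$ of type $\nu$ and depth $h$ we have Kostant's identity
\begin{equation}\label{eq:Kostant}
\partial\partial^\dagger+\partial^\dagger\partial=c(\nu,h):=\kappa h+\gamma(\mu)-\gamma(\nu).
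\end{equation}
For integrable modules, see \cite[Section 3.4]{Kum}. In bounded depth, $V_\g(k,\mu)$ agrees with its integrable quotient for all large integers $k$. Since \eqref{eq:Kostant} is polynomial in $k$, it holds at every level.

\subsection{The critical level}
We need two known theorems.

\begin{thm}[\cite{FG1,FG2}]\label{Th:FG}
Let $\mathbb V=V_\g(-h^\vee,\mu)$ and $Z=\operatorname{End}_{\affg}\mathbb V$. Then $Z$ is a polynomial algebra on homogeneous generators of positive depth, $\mathbb V$ is free over $Z$, and $\mathbb V/Z_+\mathbb V=L_\g(-h^\vee,\mu)$.
\end{thm}

\begin{thm}[\cite{EF}]\label{Th:EF}
For the PBW filtration, $\gr L_{-h^\vee}(\g)$ is the quotient of $S(\fu_-)$ by the regular sequence $T^jP_d$, $j\ge0$. Here $T$ is the translation operator and the $P_d\in S^d(\g t^{-1})^\g$ are the basic invariants.
\end{thm}

\subsection{Affine $\W$-algebras}
The Zhu $C_2$-algebra of $\W^\ell(\sll_N)$ is the polynomial algebra on the classes of $W_2,\dots,W_N$. It is the algebra of functions on the principal Slodowy slice \cite{DK}, so its Poisson bracket is zero.

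\begin{thm}[\cite{ACL}]\label{Th:ACL}
Let $\g$ be simply-laced, $\kappa\notin\mathbb Q_{\le0}$ and $\ell+h^\vee=\kappa/(\kappa+1)$. Then $\W^\ell(\g)\cong(V^k(\g)\otimes L_1(\g))^{\g[t]}$.
\end{thm}

\section{Polarizations of affine modules and of their commutants}\label{Sec:Pol}

In this section $\g$ is arbitrary and all levels are real.

\begin{defn}
Let $M$ be a $\affg$-module with a contravariant Hermitian form. A \emph{polarization} of $M$ is an orthogonal decomposition $M=\bigoplus_{p\ge0}M^p$ into graded $\g$-submodules such that $(-1)^p\la-,-\ra$ is positive definite on $M^p$ and $\fu_-M^p\subset M^p\oplus M^{p+1}$. We call $p$ the \emph{degree}.
\end{defn}

Taking adjoints gives $\fu_+M^p\subset M^p\oplus M^{p-1}$. Set
\[
F_pM=\bigoplus_{q\le p}M^q,\qquad\bF^pM=\bigoplus_{q\ge p}M^q=(F_{p-1}M)^\perp.
\]
Then $\g[t]$ preserves $F$ and $\g[t^{-1}]$ preserves $\bF$. A tensor product of polarized modules is polarized. The unitary module $L_1(\g)$ is polarized by placing it in degree zero.

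\subsection{Simple modules}

\begin{prop}\label{Pro:pol}
The module $M=L_\g(k,\mu)$ has a polarization with $M_0\subset M^0$.
\end{prop}

\begin{proof}
Let $h>0$, and suppose that the decomposition has been constructed in smaller depths. Fix a type $\nu$. Write $C_i$ for the component of $C_i(M)$ of type $\nu$ and depth $h$, and $c=c(\nu,h)$.

For $i\ge1$, the space $C_i$ only involves $M_{<h}$. It is therefore graded by the degree, and it carries the positive form equal to $(-1)^p\la-,-\ra$ on $C_i^p$. Denote adjoints for this form by $*$. On $C_i$ with $i\ge2$ we have $\partial=d_0+d_1$, where $d_j$ has degree $j$. Hence $\partial^\dagger=d_0^*-d_1^*$ on $C_{i-1}$. Separating degrees in $\partial^2=0$ and in \eqref{eq:Kostant}, we obtain
\begin{align}
&d_0^2=d_1^2=\{d_0,d_1\}=0&&\text{on }C_{\ge3},\label{eq:d2}\\
&\{d_0,d_0^*\}-\{d_1,d_1^*\}=c,\qquad\{d_0,d_1^*\}=\{d_1,d_0^*\}=0&&\text{on }C_{\ge2}.\label{eq:dd}
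\end{align}
Let $K_i=\ker d_0^*\cap\ker d_1^*\subset C_i$, so that $C_i=K_i\oplus(d_0C_{i+1}+d_1C_{i+1})$. On $K_2$ we have
\[
D:=d_0^*d_0=c+d_1^*d_1,\qquad d_1^*d_0=0,\qquad\partial^\dagger d_0=D.
\]
The two expressions for $D$, with the adjoints of \eqref{eq:d2}, show that $D$ preserves $K_2$. It is self-adjoint of degree zero, and $D(D-c)\ge0$ on $K_2$.

On $C_1$, the identity \eqref{eq:Kostant} reads $\la\partial y,\partial y'\ra=c\la y,y'\ra-\la\partial^\dagger y,\partial^\dagger y'\ra$. So for $y,y'\in K_1$ and $x,x'\in K_2$,
\[
\la\partial y,\partial y'\ra=c\la y,y'\ra,\qquad\la\partial y,\partial d_0x\ra=0,\qquad\la\partial d_0x,\partial d_0x'\ra=-\la D(D-c)x,x'\ra.
\]
Put $\epsilon=0$ if $c\ge0$ and $\epsilon=1$ otherwise, and define
\[
C_0^p=\partial d_0K_2^{p-1}+\partial K_1^{p-\epsilon}.
\]
These spaces are mutually orthogonal, and $(-1)^p\la-,-\ra$ is positive semidefinite on $C_0^p$.

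Since $d_0d_1=\partial d_1$ on $C_3$, we have $\partial d_0C_2^p=\partial d_0K_2^p$. Also $\partial d_1=-\partial d_0$ on $C_2$. It follows that $\partial C_1^p\subset C_0^p+C_0^{p+1}$, which is the required condition on $\fu_-$. In particular the $C_0^p$ span $C_0=\partial C_1$. The form on $C_0$ is nondegenerate, so the sum is direct and each summand is definite.
\end{proof}

From now on $L_\g(k,\mu)$ carries this polarization. The relations \eqref{eq:d2} and \eqref{eq:dd} then hold on all of $C_\bullet(M)$. The operators $\square_j=\{d_j,d_j^*\}$ are nonnegative, and
\[
\square_0-\square_1=c,\qquad\{\partial,\partial^*\}=\square_0+\square_1.
\]
Finite-dimensional Hodge theory gives the following.

\begin{cor}\label{Cor:van}
The differential $d_0$ is exact where $c>0$, and $d_1$ is exact where $c<0$. Where $c=0$, the homologies of $d_0$, $d_1$ and $\partial$ are all isomorphic to $\ker\square_0=\ker\square_1$.
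\end{cor}

If $\mu=0$ and $\kappa\le0$, then $c\le0$ everywhere, so $d_1\colon C_1\to C_0$ is onto in positive depth. Hence \emph{$F$ is the PBW filtration of $L_k(\g)$ for $\kappa\le0$}. For $\kappa<0$ we also have $L_k(\g)=V^k(\g)$, because \eqref{eq:Kostant} excludes singular vectors.

\subsection{Commutants}

\begin{prop}\label{Pro:coset}
Let $U$ be a polarized $\affg$-module of level $k'>-h^\vee$. Then $H^i(\g[t],\g;\gr_FU)=0$ for $i>0$, and the filtration $(F_pU)^{\g[t]}$ polarizes the form on $U^{\g[t]}$.
\end{prop}

\begin{proof}
We follow the method of \cite{FGZ,BG}. Let $V'=V^{-2h^\vee-k'}(\g)$. By the preceding remark it is polarized, with $\gr_FV'=S(\fu_-)$.

Choose an orthonormal basis $x_a=x_a^\dagger$ of $\g$, with structure constants $f_{abc}\in i\mathbb R$. Let $\Lambda$ be the Fock space of odd operators $\eta_a^\pm(m)$, $m\ne0$, whose only nonzero anticommutators are $\{\eta_a^+(m),\eta_a^-(-m)\}=m$. The modes with $m>0$ kill the vacuum. The space $\Lambda$ has a positive form with $\eta_a^+(m)^*=\operatorname{sgn}(m)\eta_a^-(-m)$. The relative semi-infinite complex is $\mathcal C=(U\otimes V'\otimes\Lambda)^\g$, with $\eta^\pm$ of ghost number $\pm1$ and differential
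\[
Q=\sum\frac1m\,x_a(-m)\eta_a^+(m)-\frac12\sum_{m+n+l=0}\frac{f_{abc}}{mn}\,\eta_a^+(m)\eta_b^+(n)\eta_c^-(l).
\]
We have $Q^2=0$ since $U\otimes V'$ has level $-2h^\vee$. The complex is finite-dimensional in each depth.

The group $SL_2$ acts on the pair $(\eta^+,\eta^-)$. Its raising operator commutes with $Q$, because $\frac1{mn}+\frac1{nl}+\frac1{lm}=0$ when $m+n+l=0$. So $Q$ generates a two-dimensional representation. Let $\tau$ be the substitution $(\eta^+,\eta^-)\mapsto(\eta^-,-\eta^+)$, and put $Q'=\tau Q\tau^{-1}$. Every linear combination of $Q$ and $Q'$ has square zero, whence $\{Q,Q'\}=0$.

Grade $\mathcal C$ by the degree in $U\otimes V'$ plus half the number of fermions. Then $Q=Q_++Q_-$, with $Q_\pm$ of degree $\pm\frac12$. Taking adjoints term by term for the positive form gives $Q'=Q_+^*-Q_-^*$. Separating degrees in $\{Q,Q'\}=0$, we find
\[
\{Q_+,Q_-^*\}=0,\qquad\{Q_+,Q_+^*\}=\{Q_-,Q_-^*\}=\tfrac12\{Q,Q^*\}.
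\]
The kernel $\mathcal H$ of this Laplacian is graded by the degree, and it represents the cohomology of both $Q$ and $Q_+$. Thus $Q$ is strict for the increasing filtration by the degree, and the induced filtration on cohomology is $\mathcal H^{\le p}$. The operator $\tau$ preserves $\mathcal H$ and reverses the ghost number.

The subspace of $\mathcal C$ that involves no $\eta^-$, and only the vacuum of $V'$, is the subcomplex $C^\bullet(\g[t],\g;U)$. Its inclusion is a filtered quasi-isomorphism. Indeed, $Q_+$ is the sum of the Koszul differential between $S(\fu_-)$ and the $\eta^-$, which raises the degree in $S(\fu_-)$ by one, and of terms which preserve that degree. The corresponding spectral sequence starts from $C^\bullet(\g[t],\g;\gr_FU)$.

So $\mathcal H$ vanishes in negative ghost number, and by symmetry in positive ghost number. This proves the first assertion. It also shows that harmonic projection is an isomorphism $U^{\g[t]}\to\mathcal H$ taking $(F_pU)^{\g[t]}$ onto $\mathcal H^{\le p}$.

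In ghost number zero the degree is an integer. Let $\la-,-\ra$ be $(-1)^p$ times the positive form in degree $p$. It extends the form on $U^{\g[t]}$. The formula for $Q'$ shows that $\ker Q'$ is orthogonal to the image of $Q$ for this form. Both $U^{\g[t]}$ and $\mathcal H$ lie in $\ker Q'$, so harmonic projection is an isometry. The second assertion follows.
\end{proof}

\section{On the representations of the contracted algebra}\label{Sec:Contr}

Let $\fa_+=\g[t,t^{-1}]/\g[t^{-1}]$, regarded as an abelian Lie algebra, and set $\fa=\g[t^{-1}]\ltimes\fa_+$. The graded dual of $\fa_+$ is the $\g[t^{-1}]$-module $\fu_-$. We consider $\fa$-modules $X=\bigoplus_{h,p\ge0}X_h^p$, graded by depth and degree, with each $X_h$ finite-dimensional. Here $\g[t^{-1}]$ has degree $0$ and $\fa_+$ has degree $-1$. A \emph{shift} of $X$ is obtained by adding nonnegative integers to the two gradings.

The basic example is
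\[
\bL_\kappa(\mu)=\gr_{\bF}L_\g(k,\mu).
\]
Its $\fu_-$-homology is computed by $d_0$, and its $\fa_+$-cohomology by $d_1^*$. The algebra $\fa$ does not depend on $k$, so there can be morphisms between modules coming from different levels.

\subsection{Admissible modules}
An \emph{$n$-truncated module} consists of spaces $X_0,\dots,X_n$ and operators between them, satisfying the relations of $\fa$ whenever all terms are defined. Let $X$ be $(n-1)$-truncated. The spaces $C_i(\fu_-,X)$ and $C^i(\fa_+,X)$ are then defined in depth $n$ for $i\ge1$. In this depth, put
\[
\sL X=\coker(C_2\to C_1),\qquad\sR X=\ker(C^1\to C^2).
\]
By the Jacobi identity, the formula $\varphi(y\otimes v)(x)=[x,y]v+y(xv)$ defines a map $\varphi\colon\sL X\to\sR X$. Extending $X$ to depth $n$ is the same as factoring $\varphi$ through a graded $\g$-module:
\[
\sL X\longrightarrow X_n\longrightarrow\sR X.
\]
The first map has kernel $H_1(\fu_-,X)_n$ and cokernel $H_0(\fu_-,X)_n$. The second has kernel $H^0(\fa_+,X)_n$ and cokernel $H^1(\fa_+,X)_n$. Naturality of $\varphi$ gives the following \emph{extension principle}: a morphism $X\to Y$ given in depths less than $n$ extends uniquely to depth $n$, provided that in each type either $X_n=\sL X$ or $Y_n=\sR Y$.

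Fix real numbers $\kappa$ and $a$, and let $c(\nu,h)=\kappa h+a-\gamma(\nu)$. We call $\kappa$ the \emph{slope} of $c$.

\begin{defn}
A module, a truncated module or a complex $X$ is \emph{admissible} for $c$ if $H_\bullet(\fu_-,X)$ vanishes where $c>0$ and $H^\bullet(\fa_+,X)$ vanishes where $c<0$. Complexes are assumed to have finite-dimensional total cohomology in each depth.
\end{defn}

By Corollary \ref{Cor:van}, a shift of $\bL_\kappa(\nu)$ starting in depth $h$ is admissible if $c(\nu,h)=0$. Note also that $c=0$ on the lowest component of any admissible module.

\begin{prop}\label{Pro:adm}
\begin{enumerate}
\item[(i)] A module is admissible if and only if $X_n=\sL X$ where $c>0$ and $X_n=\sR X$ where $c<0$.
\item[(ii)] Kernels and cokernels of morphisms between admissible modules are admissible.
\item[(iii)] An admissible truncated module has a finite filtration whose quotients are truncations of admissible shifts of modules $\bL_\kappa(\nu)$.
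\item[(iv)] The cohomology modules of an admissible complex are admissible.
\end{enumerate}
\end{prop}

\begin{proof}
We prove the statements for $n$-truncations, by induction on $n$. Let $X$ be admissible and $(n-1)$-truncated. In depth $n$ and for $i\ge2$, the group $H_i(\fu_-,X)$ vanishes where $c>0$, and $H^i(\fa_+,X)$ vanishes where $c<0$. This holds for the $\bL_\kappa(\nu)$ by Corollary \ref{Cor:van}, and in general by (iii). It proves (i). It also shows that $\sL$ is exact where $c>0$ and $\sR$ is exact where $c<0$, which gives (ii).

For (iv), consider the spectral sequence $H_j(\fu_-,H^i(X))\Rightarrow0$ in depth $n$, where $c>0$. Only the columns $j=0,1$ can be nonzero, so it degenerates and they vanish. The case $c<0$ is the same.

For (iii), let $X$ be a simple object among admissible $n$-truncated modules. If $X_{<n}=0$, then $X$ is a simple $\g$-module on which $c=0$, and we are done. Otherwise, let $Y\subset X_{<n}$ be an admissible submodule. It extends to an admissible submodule of $X$: take $Y_n=\sL Y$ where $c>0$, $Y_n=\sR Y$ where $c<0$, and the image of $\sL Y$ in $X_n$ where $c=0$. So $X_{<n}$ is simple, and $\sL X\to X_n$ is onto where $c=0$. In those types $X_n\to\sR X$ is injective, since its kernel is an admissible submodule. Thus $X_n$ is $\sL X$, $\operatorname{im}\varphi$ or $\sR X$, according as $c$ is positive, zero or negative. By Corollary \ref{Cor:van}, the modules $\bL_\kappa(\nu)$ satisfy the same recursion.
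\end{proof}

Now let $c$ be as in \eqref{eq:Kostant}. Define two admissible modules $\Delta_\kappa(\mu)$ and $\nabla_\kappa(\mu)$ as follows. Both start with $L_\g(\mu)$ in depth and degree zero. In positive depth take
\[
\Delta_n=\begin{cases}\sL\Delta&\text{where }c\ge0,\\ \sR\Delta&\text{where }c<0,\end{cases}
\qquad
\nabla_n=\begin{cases}\sL\nabla&\text{where }c>0,\\ \sR\nabla&\text{where }c\le0.\end{cases}
\]

\subsection{The modules of slope zero}

\begin{lem}\label{Lem:lift}
Let $M$ be a $\affg$-module of any level with $M_0=L_\g(\mu)$. Assume that, in positive depth, $H_\bullet(\fu_-,M)$ vanishes in the types with $\gamma(\nu)\le\gamma(\mu)$ and $H^\bullet(\fu_+,M)$ vanishes in the other types. Place $M_0$ in degree zero, and define recursively
\[
\bF^pM=\begin{cases}\fu_-\bF^pM&\text{in the types with }\gamma(\nu)\le\gamma(\mu),\\ \{v\colon\fu_+v\subset\bF^{p-1}M\}&\text{in the other types.}\end{cases}
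\]
Then $\gr_{\bF}M\cong\Delta_0(\mu)$.
\end{lem}

\begin{proof}
The identity $x(yv)=[x,y]v+y(xv)$ shows inductively that $\fu_-\bF^p\subset\bF^p$ and $\fu_+\bF^p\subset\bF^{p-1}$. Assume the result in depths less than $n$. In the first case, $M_n$ is the cokernel of $C_2(\fu_-,M)\to C_1(\fu_-,M)$ with the quotient filtration. The associated graded complex is exact at $C_2$, by the proof of Proposition \ref{Pro:adm} if $\gamma(\nu)<\gamma(\mu)$. If $\gamma(\nu)=\gamma(\mu)$, the same proof applies with a small positive slope $\varepsilon$, since $\Delta_0(\mu)=\nabla_\varepsilon(\mu)$ in depths at most $n$. So the map is strict, and $\gr M_n=\sL(\gr M)$.

In the second case, $M_n$ is the kernel of $C^1(\fu_+,M)\to C^2(\fu_+,M)$. Filter $C^i$ by the cochains with values in $\bF^{p-i}M$. The associated graded complex is that of $\fa_+$, and it is exact at $C^2$. Again the map is strict, and $\gr M_n=\sR(\gr M)$.
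\end{proof}

\begin{prop}\label{Pro:crit}
There is a bigraded polynomial algebra $B$ acting on $\Delta=\Delta_0(\mu)$ by $\fa$-endomorphisms, with the following properties.
\begin{enumerate}
\item[(i)] The component of type $\mu$ of $\Delta^{\fa_+}$ is $B\cdot L_\g(\mu)$.
\item[(ii)] $\Delta$ is free over $B$, and $\Delta/B_+\Delta\cong\bL_0(\mu)$.
\item[(iii)] $B_+/B_+^2\cong\Hom_\g\big(L_\g(\mu),H_1(\fu_-,\bL_0(\mu))\big)$ as bigraded spaces.
\end{enumerate}
\end{prop}

\begin{proof}
Use the notation of Theorem \ref{Th:FG}, and write $L=L_\g(-h^\vee,\mu)$ and $\bL=\bL_0(\mu)$. The module $\mathbb V$ is free over $\fu_-$, so by \eqref{eq:Kostant} Lemma \ref{Lem:lift} applies to it. If $z\in Z$ maps $\mathbb V_0$ into $\bF^r$, the recursion shows that $z\bF^p\subset\bF^{p+r}$ for all $p$. This filters $Z$. The commutative algebra $B=\gr Z$ acts on $\Delta$, and $B\otimes L_\g(\mu)$ injects into $\Delta^{\fa_+}$.

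Forgetting the degree, we have $\ch\Delta=\ch Z\cdot\ch\bL$. So the factors of $\Delta$ given by Proposition \ref{Pro:adm}(iii) are shifts of $\bL$, and exactly $\dim Z_h$ of them start in depth $h$. By Corollary \ref{Cor:van}, the component of type $\mu$ of $\bL^{\fa_+}$ lies in depth zero. Left exactness of invariants now gives (i).

The submodule $B_+\Delta$ is admissible by Proposition \ref{Pro:adm}(ii), and it contains $B_+\cdot L_\g(\mu)$. By the same count it contains all the factors that start in positive depth. So $\Delta/B_+\Delta=\bL$. By the graded Nakayama lemma there is a surjection $B\otimes\bL\to\Delta$ of $B$-modules, and it is bijective by comparison of characters. This is (ii).

In type $\mu$ and positive depth, $H_0$ and $H_1$ of $\fu_-$ vanish on $\Delta$ and on $\mathbb V$. Hence, in this type,
\[
H_0(\fu_-,B_+\Delta)\cong H_1(\fu_-,\bL)\cong H_1(\fu_-,L)\cong H_0(\fu_-,Z_+\mathbb V),
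\]
the middle isomorphism being Corollary \ref{Cor:van}. The last space is a quotient of $(Z_+/Z_+^2)\otimes L_\g(\mu)$. The first maps onto $(B_+/B_+^2)\otimes L_\g(\mu)$, since $B_+\Delta/B_+^2\Delta\cong(B_+/B_+^2)\otimes\bL$. Thus in each depth $B$ needs at most as many generators as the polynomial algebra $Z$. The two algebras have the same Hilbert series. So $B$ is polynomial, the numbers of generators agree, and (iii) follows.
\end{proof}

\subsection{Truncation by type}\label{Sub:trunc}
In the derived category of $\g$-integrable $\fa$-modules graded by $h,p\ge0$, let $\mathcal D$ consist of the complexes with finite-dimensional total cohomology in each depth. Fix a real number $C$. Call a type $\nu$ \emph{small} if $\gamma(\nu)\le C$, and \emph{large} otherwise.

Let $I(\nu,h,p)$ be the module induced from $L_\g(\nu)$, placed in depth $h$ and degree $p$ and killed by $\fa_+$. As a $\g[t^{-1}]$-module it is $U(\fu_-)\otimes L_\g(\nu)$. Frobenius reciprocity and the Koszul resolution give
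\[
\Hom_{\mathcal D}(I(\nu,h,p),X[i])=\Hom_\g\big(L_\g(\nu),H^i(\fa_+,X)_h^p\big).
\]
Given $X\in\mathcal D$, kill its $\fa_+$-cohomology of large type in depths $h=0,1,2,\dots$ in turn, by taking cones of maps from such modules. The step in depth $h$ changes nothing in smaller depths. In the limit we obtain a triangle
\begin{equation}\label{eq:triangle}
X'\longrightarrow X\longrightarrow\sS_CX\longrightarrow X'[1].
\end{equation}
Here $H^\bullet(\fa_+,\sS_CX)$ has only small types, and $X'$ is an iterated extension of complexes $I(\nu,h,p)[i]$ with $\nu$ large. There are no nonzero morphisms from a complex of the latter kind to one of the former kind. So $\sS_C$ is a triangulated functor, a Bousfield localization. It has the following properties.
\begin{enumerate}
\item[(S1)] If $X$ is acyclic in depths at most $n$, so is $\sS_CX$.
\item[(S2)] For fixed $X$ and $n$, the map $X\to\sS_CX$ is an isomorphism in depths at most $n$ when $C$ is large enough.
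\item[(S3)] $\sS_C\Delta_0(\mu)$ is $\Delta_0(\mu)$ if $\mu$ is small, and $0$ if $\mu$ is large.
\item[(S4)] $\sS_CX=0$ for $C<0$. If $C$ is the only value of $\gamma$ on dominant weights in the interval $(C',C]$, then the fibre of $\sS_CX\to\sS_{C'}X$ is admissible for $c=C-\gamma(\nu)$.
\end{enumerate}
The first two are clear from the construction. For the other two, note that $H_\bullet(\fu_-,X')$ has only large types. Note also that the cohomology of lowest depth of a complex survives both in its $\fu_-$-homology and in its $\fa_+$-cohomology. So $\sS_CX=0$ whenever $H_\bullet(\fu_-,X)$ has only large types.

\section{Comparison of the boundary level with the critical level}\label{Sec:Neutral}

From now on $\g=\sll_N$ and $\kappa=N/u$, with $N$ and $u$ coprime. By the extension principle there is a unique morphism
\[
j\colon\bL_\kappa(0)\longrightarrow\Delta_0(0)
\]
that is the identity in depth zero. Let $K\in\mathcal D$ be its fibre. The aim of this section is the following result.

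\begin{thm}\label{Th:key}
For every $C$, the cohomology of $\sS_CK$ lies in positive cohomological degrees.
\end{thm}

We shall prove that $H^0(\sS_CK)$ is neutral in each degree, and also that it has no nonzero homogeneous neutral vector.

\subsection{Neutral modules}
Let $\xi=\operatorname{diag}(1,0,\dots,0)-\frac1N\in\mathfrak h$. Every root takes one of the values $0,\pm1$ on $\xi$, whereas $\varpi_i(\xi)=1-i/N$ is never an integer. Let $A=\C[\xi(-1),\xi(-2),\dots]$ be the enveloping algebra of the abelian Lie algebra $\mathfrak r=t^{-1}\C[t^{-1}]\xi$. A character $\chi$ of $A$ is \emph{rational} if
\[
f_\chi(s)=\exp\sum_{m\ge1}\chi(\xi(-m))\frac{s^m}m
\]
is a rational function. For instance, $\chi(\xi(-m))=\sum_i\beta_iz_i^m$ gives $f_\chi=\prod_i(1-z_is)^{-\beta_i}$.

Let $I_r$ be the kernel of the homomorphism
\[
A\to\C[y_1,\dots,y_r,y_1',\dots,y_r'],\qquad\xi(-m)\mapsto\sum_i(y_i^m-y_i'^{\,m}).
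\]
Its zeros are the $\chi$ for which $f_\chi$ is a quotient of two polynomials of degree at most $r$. Indeed, this condition is closed, being given by the vanishing of Hankel minors.

An $A$-module is \emph{neutral} if, for some $r$, every element of $I_r$ acts locally nilpotently on it. A vector $w$ is neutral if $Aw$ is. Subquotients, extensions and tensor products of neutral modules are neutral. The adjoint module $\g[t^{-1}]$ is neutral, with $r=1$.

\begin{lem}\label{Lem:free}
If $\mu\ne0$, then $\Delta=\Delta_0(\mu)$ has no nonzero neutral vector.
\end{lem}

\begin{proof}
By construction, the part $\Delta^0$ of degree zero has only types with $\gamma(\nu)\le\gamma(\mu)$. Let $v$ be the highest-weight vector of depth zero. Then $\xi(-m)v\in\Delta^0$ is killed by $\fa_+$, and by \eqref{eq:gamma} it is a highest-weight vector of weight $\mu$. So $\xi(-m)v=b_mv$ for some $b_m\in B$, by Proposition \ref{Pro:crit}(i). Define a twisted action of $A$ on $\Delta$ by the operators $\xi(-m)-b_m$.

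We claim that every vector is neutral for the twisted action. The vectors with this property form a $\g[t^{-1}]$-submodule, because the action map $\g[t^{-1}]\otimes\Delta\to\Delta$ remains $A$-linear. This submodule contains $v$. Over $\g[t^{-1}]$, the module $\Delta$ is generated by $v$ and by the weight spaces of dominant weights $\lambda$ with $\gamma(\lambda)>\gamma(\mu)$. By \eqref{eq:gamma}, such a weight does not occur in $\Delta^{\fa_+}$. So the corresponding weight space of $\Delta^p$ embeds $A$-linearly in $\fu_-\otimes\Delta^{p-1}$. The claim follows by induction on $p$.

Suppose that $w\ne0$ is neutral for the original action. It is then neutral for the difference $\xi(-m)\mapsto b_m$ of the two commuting actions. As $\Delta$ is free over the domain $B$, some $I_r$ maps to zero in $B$. Hence $I_rv=0$.

Write $\mu=\sum_l\varpi_{i_l}$ and let $Y=\bigotimes_lL_\g(\varpi_{i_l})[z_l]$, where $t^{-1}$ acts on the $l$-th factor by $z_l$. All types of $Y$ satisfy $\gamma(\nu)\le\gamma(\mu)$, and in these types $\Delta^0$ is defined by $\sL$. So there is a $\g[t^{-1}]$-map $\Delta^0\to Y$ sending $v$ to the product of the highest-weight vectors. On this product, $\xi(-m)$ acts by $\sum_l\varpi_{i_l}(\xi)z_l^m$. For distinct nonzero values of the $z_l$, this character is not rational. That contradicts $I_rv=0$.
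\end{proof}

A \emph{test module} is an ungraded $\g[t^{-1}]$-module $Y$ that is a union of finite-dimensional submodules, and on which $A$ has finitely many eigencharacters, none of them rational. In the next lemma, $\Hom$ and $\Ext$ are taken among ungraded $\g$-integrable $\g[t^{-1}]$-modules.

\begin{lem}\label{Lem:test}
\begin{enumerate}
\item[(i)] If $M$ is neutral and $Y$ is a test module, then $\Ext^\bullet(M,Y)=0$.
\item[(ii)] Suppose that $M$ has finitely many types and is not neutral. Then there is a dominant weight $\lambda$ whose weight space in $M$ is not neutral, and a test module $Y$ with all weights at most $\lambda$, such that $\Hom(M,Y)\ne0$.
\item[(iii)] $\Hom(L_k(\g),Y)=0$ for every test module $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) These groups are direct summands of $\Ext^\bullet_{\fu_-}(M,Y)$. The Hochschild--Serre spectral sequence of the subalgebra $\mathfrak r\subset\fu_-$ starts from the groups $\Ext_A^\bullet(\bigwedge^i(\fu_-/\mathfrak r)\otimes M,Y)$. The first argument is neutral, say for $I_r$. Choose an element of $I_r$ that vanishes at no eigencharacter of $Y$. It is locally nilpotent on the first argument and bijective on $Y$, so these groups vanish.

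(ii) There is a finite filtration of $M$ in which each quotient $P=M_i/M_{i-1}$ is generated by its weight space $P_\lambda$, where $\lambda$ is a maximal weight of $M/M_{i-1}$. We use two facts about Weyl modules of current algebras \cite{CP,CFK}. First, $S(t^{-1}\mathfrak h[t^{-1}])$ acts on $P_\lambda$ through a finitely generated algebra $A_\lambda$, whose characters are $x(-m)\mapsto\sum_l\varpi_{i_l}(x)z_l^m$ with $\sum_l\varpi_{i_l}=\lambda$. Second, the local Weyl module attached to such a character is finite-dimensional.

As an $A$-module, $P$ is a quotient of a finite sum of modules $\g[t^{-1}]^{\otimes n}\otimes P_\lambda$. So $P$ is neutral if $P_\lambda$ is. Take the last $i$ for which $P_\lambda$ is not neutral; then $M/M_i$ is neutral. The characters of $A_\lambda$ that are rational on $A$ are all zeros of a single $I_r$. Hence the support of $P_\lambda$ contains a character $\chi$ that is not rational on $A$.

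Choose a nonzero map from $P_\lambda$ to the injective hull of $\chi$ over $A_\lambda$. Let $Y$ be the quotient of $P$ by the submodule generated by the kernel of this map. Then $Y_\lambda\ne0$, and $Y$ is a union of finite extensions of quotients of the local Weyl module of $\chi$. It has finitely many eigencharacters, each differing from $\chi$ by a rational one. So $Y$ is a test module. By (i), the map $M_i\to Y$ extends to $M$.

(iii) A nonzero image of $L_k(\g)$ in $Y$ is cyclic, hence finite-dimensional. It has a simple quotient, which is a tensor product of evaluation modules $L_\g(\lambda_i)$ at distinct points $t^{-1}=z_i$. Since $A$ has no rational eigencharacter on it, there is an $i$ with $z_i\ne0$ and $\lambda_i\ne0$.

Let $\phi$ be the resulting map from $V^k(\g)$ to this quotient. For $v=x_1(-m_1)\cdots x_r(-m_r)\vac$ of depth $n$,
\[
\phi(e^{sT}v)=\prod_{a=1}^r\Big(\sum_l\Big(\frac{z_l}{1-sz_l}\Big)^{m_a}x_a^{(l)}\Big)\phi(\vac),
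\]
where $x^{(l)}$ acts on the $l$-th factor. The coefficient of the pole of order $n$ at $s=1/z_i$ is $(x_1\cdots x_r)^{(i)}\phi(\vac)$, up to a nonzero factor depending only on $n$. Moreover, $(-1)^nx_1\cdots x_r$ is the antipode of the image of $v$ in the Zhu algebra $U(\g)$.

The vector $\phi(\vac)$ is nonzero and $\g$-invariant, so its components in the $i$-th factor span $L_\g(\lambda_i)$. The maximal ideal of $V^k(\g)$ is $T$-stable and killed by $\phi$. It follows that $L_\g(\lambda_i)^*$ is a module over the Zhu algebra of $L_k(\g)$. But at the boundary admissible level $k$, the only simple ordinary $L_k(\g)$-module is $L_k(\g)$ itself \cite{Ara}. This contradicts $\lambda_i\ne0$.
\end{proof}

\subsection{Variation of the slope}

\begin{prop}\label{Pro:wall}
The complex $\sS_CK$ has no cohomology in negative cohomological degrees, and $H^0(\sS_CK)$ has no nonzero homogeneous neutral vector.
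\end{prop}

\begin{proof}
Suppose that $w$ is such a vector, of depth $h_0$. By Lemma \ref{Lem:free}, its annihilator in $A$ kills no nonzero vector of $\Delta_0(\mu)$ for $\mu\ne0$. So this annihilator contains homogeneous elements $D_1,\dots,D_l$ with no common kernel in the finite-dimensional spaces $\Delta_0(\mu)_{\le h_0}$, for $0<\gamma(\mu)\le C$. Fix $n$ at least $h_0$ plus the largest depth of the $D_i$. For the first assertion of the proposition, take instead any $n$, with $h_0=-1$ and no $D_i$.

Call $X\in\mathcal D$ \emph{tame} if $H^{<0}(\sS_CX)$ vanishes in depths at most $n$ and the $D_i$ have no common kernel in $H^0(\sS_CX)_{\le h_0}$. It suffices to show that $K$ is tame. Tame objects are stable under extensions and under $[-1]$. By (S1), they include all objects that are acyclic in depths at most $n$. By (S3), they include the shifts of $\Delta_0(\mu)$ for $\mu\ne0$.

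Let $\Pi$ be the finite set of pairs $(\nu,h)$ with $h\le n$ and $L_\g(\nu)\subset(\C\oplus\g)^{\otimes h}$. We only consider modules whose types in depths at most $n$ belong to $\Pi$. This condition is preserved by $\sL$ and $\sR$. Choose $0=\kappa_0<\kappa_1<\dots<\kappa_r=\kappa$ so as to include every number
\[
\frac{\gamma(\nu')-\gamma(\nu)}{h'-h},\qquad(\nu,h),(\nu',h')\in\Pi,\quad h'>h,
\]
that lies in $(0,\kappa]$. The extension principle gives morphisms
\begin{equation}\label{eq:step}
\nabla_{\kappa_i}(\mu)\longrightarrow\Delta_{\kappa_{i-1}}(\mu).
\end{equation}
Shift both modules to start in depth $h$, where $(\mu,h)\in\Pi$. They are then defined by the same recursion in depths at most $n$, so \eqref{eq:step} is an isomorphism there.

We prove by induction on $i\ge1$ that \emph{an admissible module $X$ of slope $\kappa_i$ is tame if its lowest component has no $\g$-invariants.} By the induction hypothesis, or by (S3) if $i=1$, the shifts of $\Delta_{\kappa_{i-1}}(\mu)$ under consideration are tame for $\mu\ne0$. By \eqref{eq:step}, so are those of $\nabla_{\kappa_i}(\mu)$.

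Now use descending induction on the lowest depth $h$ of $X$, the case $h>n$ being clear. By the extension principle, the identity of $X_h$ extends to a morphism $f$ from $X$ to a finite sum of such shifts of modules $\nabla_{\kappa_i}(\mu)$. Its kernel and cokernel are admissible and start in larger depth. Their lowest components have no invariants, because $c=0$ on them and the slope is positive. So they are tame. The fibre of $f$ is an extension of $(\coker f)[-1]$ by $\ker f$, so it is tame. Therefore $X$ is tame.

Finally, by uniqueness, $j$ is the composite
\[
\bL_{\kappa_r}(0)\to\nabla_{\kappa_r}(0)\to\Delta_{\kappa_{r-1}}(0)\to\nabla_{\kappa_{r-1}}(0)\to\cdots\to\nabla_{\kappa_1}(0)\to\Delta_0(0).
\]
The arrows \eqref{eq:step} are isomorphisms in depths at most $n$. Each of the others has a kernel and a cokernel that start in positive depth and are admissible for $\kappa_ih-\gamma(\nu)$, with $i\ge1$. So all the fibres are tame, and so is $K$.
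\end{proof}

\begin{prop}\label{Pro:neutral}
Let $C\ge0$, $\bL=\bL_\kappa(0)$ and $E=\sS_C\bL$. For each $p$, the total cohomology of the degree $p$ part $E^p$ is neutral.
\end{prop}

\begin{proof}
By Proposition \ref{Pro:wall} and (S3), we have $H^i(E)=0$ for $i<0$. The modules $I(\nu,h,p)$ are projective among $\g$-integrable $\g[t^{-1}]$-modules. So \eqref{eq:triangle} gives, for a test module $Y$ with small types,
\begin{equation}\label{eq:RHom}
\mathrm{R}\!\Hom(E^p,Y)\cong\mathrm{R}\!\Hom(\bL^p,Y).
\end{equation}
We prove by induction on $p$ that $H^\bullet(E^p)$ has finitely many types, is bounded, and is neutral.

In degree $p$, the $\fa_+$-cohomology of $E$ is computed by the total complex of
\[
E^p\longrightarrow\fu_-\otimes E^{p-1}\longrightarrow\cdots\longrightarrow{\textstyle\bigwedge^p}\fu_-\otimes E^0.
\]
This is a complex of $\g[t^{-1}]$-modules whose cohomology has only small types. By the induction hypothesis, $H^\bullet(E^p)$ therefore has finitely many types. Using \eqref{eq:gamma}, we also see that its weight spaces of large dominant weight are neutral, and that they vanish in cohomological degrees greater than some $b\ge0$.

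Suppose that $H^i(E^p)\ne0$ for some $i>b$, and take the least depth in which this happens. The classes in question have small type. In this depth, the terms $\bigwedge^{\ge1}\fu_-\otimes E^p$ contribute only to cohomological degrees less than $b$. So these classes survive in the $\fu_-$-homology of $E^p$, in positive cohomological degree. This is impossible, because in small types that homology equals $H_\bullet(\fu_-,\bL^p)$. Hence $H^\bullet(E^p)$ is bounded.

Suppose that some $H^i(E^p)$ is not neutral, and take the largest such $i$. Apply Lemma \ref{Lem:test}(ii) to it. The weight $\lambda$ obtained there must be small, so $Y$ has small types. By Lemma \ref{Lem:test}(i), the higher cohomology modules do not contribute to $\mathrm{R}\!\Hom(E^p,Y)$. Thus \eqref{eq:RHom} gives
\[
\Ext^{-i}(\bL^p,Y)\cong\Hom(H^i(E^p),Y)\ne0.
\]
As $i\ge0$, this forces $i=0$, and we obtain a nonzero map $\bL^p\to Y$.

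For $q<p$ we have $\Ext^1(\bL^q,Y)=0$, by \eqref{eq:RHom}, the induction hypothesis and Lemma \ref{Lem:test}(i). So this map extends from $\bL^p=\bF^p/\bF^{p+1}$ to the $\g[t^{-1}]$-module $L_k(\g)/\bF^{p+1}$. That contradicts Lemma \ref{Lem:test}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:key}]
We may assume $C\ge0$. By (S3), $H^0(\sS_CK)$ is a submodule of $H^0(\sS_C\bL_\kappa(0))$. Its homogeneous vectors are neutral by Proposition \ref{Pro:neutral}. The theorem now follows from Proposition \ref{Pro:wall}.
\end{proof}

\section{The $\RR$-filtration of $\W_\ell(\sll_N)$}\label{Sec:W}

We keep $\g=\sll_N$ and $\kappa=N/u$. For an $\fa$-module or complex $X$, consider the Chevalley--Eilenberg complex
\[
\Theta(X)=C_\bullet\big(\fu_-,X\otimes L_1(\g)\big)^\g,
\]
with $C_i$ in cohomological degree $-i$. In depth $n$ it depends only on $X_{\le n}$.

\begin{prop}\label{Pro:theta}
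If $X$ is an admissible module of nonnegative slope, then $\Theta(X)$ has cohomology only in cohomological degree zero. The map
\[
H^0\Theta(j)\colon H^0\Theta(\bL_\kappa(0))\longrightarrow H^0\Theta(\Delta_0(0))
\]
is injective.
\end{prop}

\begin{proof}
For $\kappa'\ge0$, the complex $\Theta(\bL_{\kappa'}(\mu))$ is the Hermitian dual of $C^\bullet(\g[t],\g;\gr_FU)$, where $U=L_\g(\kappa'-h^\vee,\mu)\otimes L_1(\g)$. The first assertion thus follows from Propositions \ref{Pro:coset} and \ref{Pro:adm}(iii).

By (S4), the complex $\sS_CK$ is a finite extension of admissible complexes of slope zero. By Theorem \ref{Th:key}, their cohomology lies in positive cohomological degrees. It consists of admissible modules, by Proposition \ref{Pro:adm}(iv). So the cohomology of $\Theta(\sS_CK)$ lies in positive cohomological degrees. By (S2), the same holds for $\Theta(K)$. Finally, $H^0\Theta(K)$ is the kernel of $H^0\Theta(j)$.
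\end{proof}

We now interpret $j$ in terms of vertex algebras. The Hermitian dual of $V^k(\g)$ is cofree over $\fu_+$. By \eqref{eq:Kostant}, its $\fu_-$-homology has no invariants in positive depth. So Lemma \ref{Lem:lift} applies to it with $\mu=0$. Let $G_p\subset V^k(\g)$ be the annihilator of its subspace $\bF^{p+1}$. Then $\gr_GV^k(\g)$ is dual to $\Delta_0(0)$, and
\[
G_{-1}=0,\qquad\vac\in G_0,\qquad\g[t]G_p\subset G_p,\qquad\fu_-G_p\subset G_{p+1}.
\]
In positive depth, the recursion of Lemma \ref{Lem:lift} becomes:
\begin{enumerate}
\item[(G1)] in each nontrivial type, $G_p=\fu_-G_{p-1}$;
\item[(G2)] an invariant vector $v$ lies in $G_p$ if and only if $\fu_+v\subset G_p$.
\end{enumerate}

\begin{lem}\label{Lem:mult}
If $a\in G_p$ and $b\in G_q$, then $a_{(n)}b\in G_{p+q}$ for all $n$.
\end{lem}

\begin{proof}
Use induction on the sum of the depths of $a$, $b$ and $a_{(n)}b$. If $a=x(-m)a'$ with $a'\in G_{p-1}$, apply the induction hypothesis to the terms of
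\[
a_{(n)}b=\sum_{i\ge0}\binom{m+i-1}{i}\Big(x(-m-i)\,a'_{(n+i)}b-(-1)^ma'_{(n-m-i)}x(i)b\Big).
\]
If $b=x(-m)b'$ with $b'\in G_{q-1}$, use in the same way
\begin{equation}\label{eq:comm}
[x(r),a_{(n)}]=\sum_{i\ge0}\binom ri\big(x(i)a\big)_{(n+r-i)}.
\end{equation}
By (G1), it remains to treat invariant $a$ and $b$. Then $v=a_{(n)}b$ is invariant, and we may assume it has positive depth. For $r>0$, the formula \eqref{eq:comm} and the induction hypothesis give $x(r)v\in G_{p+q}$. So $v\in G_{p+q}$ by (G2).
\end{proof}

By Theorem \ref{Th:ACL}, we may identify $\W^\ell(\g)$ with $(V^k(\g)\otimes L_1(\g))^{\g[t]}$. Filter it by $G_p\W^\ell(\g)=(G_p\otimes L_1(\g))^{\g[t]}$. The vanishing in Proposition \ref{Pro:theta} shows that
\begin{equation}\label{eq:grW}
\gr_G\W^\ell(\g)=\big(\gr_GV^k(\g)\otimes L_1(\g)\big)^{\g[t]}\cong\big(H^0\Theta(\Delta_0(0))\big)^*.
\end{equation}

\begin{prop}\label{Pro:univ}
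On $\W^\ell(\g)$ we have $G=\RR$, for any choice of the generators $W_d$. This filtration is good.
\end{prop}

\begin{proof}
We have $V^k(\g)_h\subset G_h$. By (G2), the invariants of depth $h>0$ lie in $G_{h-1}$. The component in $V^k(\g)_h\otimes\vac$ of an element of $\W^\ell(\g)_h$ is invariant, so
\begin{equation}\label{eq:drop}
\W^\ell(\g)_h\subset G_{h-1}\W^\ell(\g)\qquad(h>0).
\end{equation}
With Lemma \ref{Lem:mult}, this gives $\RR_p\subset G_p$.

Let $B$ be the algebra of Proposition \ref{Pro:crit} for $\mu=0$. By part (iii) of that proposition and Corollary \ref{Cor:van}, its generators correspond to the invariant classes in $H_1(C_\bullet(L_{-h^\vee}(\g)),d_1)$. At the critical level $F$ is the PBW filtration, so this is the first Koszul homology of $\gr L_{-h^\vee}(\g)$ over $S(\fu_-)$. By Theorem \ref{Th:EF}, it has a basis indexed by the relations $T^mP_d$, for $2\le d\le N$ and $m\ge0$. The class of $T^mP_d$ lies in $\fu_-\otimes\gr_{d-1}L_{-h^\vee}(\g)$. Recording the depth by $q$ and the degree by $y$, we get
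\begin{equation}\label{eq:char}
\ch B=\prod_{d=2}^N\prod_{m\ge0}\big(1-y^{d-1}q^{d+m}\big)^{-1}.
\end{equation}
Proposition \ref{Pro:crit}(ii), Proposition \ref{Pro:theta} and \eqref{eq:grW} give
\[
\ch\gr_G\W^\ell(\g)=\ch B\cdot\ch H^0\Theta(\bL_0(0)).
\]
At $y=1$, the product \eqref{eq:char} is already the character of $\W^\ell(\g)$. So the last factor is $1$. In each conformal weight, $\dim G_p$ is therefore the number of ordered monomials in the derivatives of the $W_d$ with $\sum(d_i-1)\le p$. These monomials are linearly independent and lie in $\RR_p$. Hence $G_p=\RR_p$.

By Li's criterion \cite{Li}, the filtration $\RR$ is good as soon as $(W_d)_{(n)}W_e\in\RR_{d+e-3}$ for all $n\ge0$. For $n\ge1$ this follows from \eqref{eq:drop}. For $n=0$, recall that the Poisson bracket of the $C_2$-algebra is zero. So $(W_d)_{(0)}W_e$ is a combination of ordered monomials of conformal weight $d+e-1$, each containing a derivative. Such a monomial has degree at most $d+e-3$.
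\end{proof}

The two main theorems now follow.

\begin{proof}[Proof of Theorem \ref{Th:B}]
Let $U=L_k(\g)\otimes L_1(\g)$ and $W=U^{\g[t]}$, filtered by $F_pW=(F_pU)^{\g[t]}$. Since $\kappa>0$, Corollary \ref{Cor:van} shows that the filtration $F$ of $L_k(\g)$ satisfies (G2). By induction on the depth, using (G1) and (G2), the projection $V^k(\g)\to L_k(\g)$ maps $G_p$ into $F_p$. The transpose of its associated graded map is a morphism of $\fa$-modules equal to the identity in depth zero. So it is $j$.

As in \eqref{eq:grW}, the space $\gr_FW$ is dual to $H^0\Theta(\bL_\kappa(0))$. By Proposition \ref{Pro:theta}, the map $\gr_G\W^\ell(\g)\to\gr_FW$ is surjective. The filtrations are finite in each conformal weight, so $G_p\W^\ell(\g)$ maps onto $F_pW$. By Proposition \ref{Pro:univ}, this says that $F_pW=\RR_pW$.

In particular $W$ is a quotient of $\W^\ell(\g)$. Its invariant form is nondegenerate by Proposition \ref{Pro:coset}. So $W$ is the simple quotient $\W_\ell(\g)$, in agreement with \cite{ACL}.
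\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:A}]
Keep the same notation. The conjugation $x\mapsto-x^\dagger$ induces an antilinear involutive automorphism $\sigma$ of $V^k(\g)\otimes L_1(\g)$ and of $U$, and it preserves the two commutants. The contravariant Hermitian form of $U$ is $(\sigma a,b)$, where $(-,-)$ is the normalized invariant bilinear form. The latter restricts to the invariant bilinear form of $W$.

The filtration $\RR$ of $W$ has $\RR_0=\C\vac$. It is good, being the image of a good filtration. It is $\sigma$-stable, because it does not depend on the choice of generators. By Theorem \ref{Th:B} it equals $(F_pU)^{\g[t]}$. Since $U$ has level $k+1>-h^\vee$, Proposition \ref{Pro:coset} shows that it polarizes the Hermitian form. Thus $\W_\ell(\sll_N)$ is graded unitary.
\end{proof}

\end{document}
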